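\documentclass[12pt]{article}
\usepackage{mathrsfs,amsmath,amssymb}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ms}[1]{\mathscr #1}

\title{Systems of quadratic forms and finiteness of $u$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $k$ be a totally imaginary number field and $K$ the function field of a curve over $k$. The $u$-invariant $u(K)$ is the supremum of the dimensions of the anisotropic quadratic forms over $K$. Lieblich, Parimala and Suresh ([LPS], Theorem 4.5) proved that $u(K)$ is finite, provided that Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction for $0$-cycles of degree $1$ is true. Their argument goes through the period-index problem. It uses Kato's filtration of the Brauer group, resolution of singularities, moduli of twisted sheaves, Merkurjev's theorem and results on $H^3(K,\mu_2)$. Suresh [Su] later sharpened the input in degree $3$, but the bound in degree $2$ remained conditional.

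We give a direct proof, with no Brauer groups and no Galois cohomology. It does not need the conjecture either (cf.\ Theorem 4.1).

\paragraph*{Theorem.} If $K$ is the function field of a curve over a totally imaginary number field, then $u(K)\le 32$.

\vskip 3mm

Take a form in $m$ variables over $K$ and look for a zero with bounded poles. This gives a system of quadratic forms over $k$. We say that a system satisfies $R(c)$ if, for every $\rho$, its linear combinations of rank at most $\rho$ form a variety of dimension at most $\rho/c$. The proof has three steps.
\begin{enumerate}
\item If $c>16$, a system satisfying $R(c)$ over a $p$-adic field with large residue field has a nonsingular zero (cf.\ Proposition 1.3).
\item If $c<m/2$, the poles can be chosen so that our system satisfies $R(c)$ (cf.\ Proposition 2.1).
\item If $c>4$, a system satisfying $R(c)$ over a number field, with nonsingular zeros over all completions, has a nontrivial zero (cf.\ Theorem 3.3).
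\end{enumerate}
An extension of $k$ of odd degree makes all residue fields large, and Springer's theorem concludes. The other tools are Riemann--Roch, B\'ezout's theorem, Hensel's lemma, Weyl's inequality and a standard inequality for determinants of lattices. The period-index results of [LPS] are neither used nor reproved.

The last section is a complement, not needed for the theorem above. It replaces step 1 by Leep's theorem on $p$-adic curves and obtains the exact value (cf.\ Theorem 5.3).

\paragraph*{Theorem.} For $K$ as above, $u(K)=8$.

\vskip 3mm

\noindent{\bf Sources of the ideas:} Bounding the poles is the method of Tsen and Lang. Its combination with Springer's theorem comes from Leep [Le] and from [CTPS]. Section 1 is a cruder and shorter version of Heath-Brown's minimization and counting argument [HB]. In Section 3 the major arcs are handled as in Birch [Bi], and the search for a mean value bound was suggested by Rydin Myerson's work [RM]. Lemma 3.1 is a discrete version of the height inequalities of Eskin, Margulis and Mozes [EMM], iterated in the manner of [KKLM]. Such heights are applied to the theta sum of a single form in [BGHM].

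Kim and Yeon [KY] have recently obtained the asymptotic formula for smooth complete intersections of $r$ quadrics in at least $4r+1$ variables. We know their paper only from excerpts. It may overlap with Section 3 in method or in statement, and we claim no priority for that section. The systems needed here are singular and contain forms of bounded rank, and we prove what we need about them in full.

\section*{1. Systems of quadratic forms over $p$-adic fields}

A {\it system} over a field $F$ is a map $Q:F^n\to F^r$, $r\ge1$, whose coordinates are quadratic forms. Put
$$B(x,y)=Q(x+y)-Q(x)-Q(y).$$
For a vector $\alpha$ with $r$ coordinates, let $M_\alpha$ be the matrix of the bilinear form $\alpha\cdot B$, and let $\rk\alpha$ be its rank. A zero $x$ of $Q$ is {\it nonsingular} if $B(x,\cdot)$ is onto, that is, if $M_\alpha x\ne0$ for all $\alpha\ne0$ in $F^r$.

\paragraph*{Condition $R(c)$:} For every integer $\rho\ge0$,
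$$\dim\{\alpha\in\overline F^{\,r}\mid \rk\alpha\le\rho\}\le\rho/c .$$

This condition is unaffected by changes of basis and by extensions of $F$.

We recall a consequence of B\'ezout's theorem. If a closed subscheme of affine $r$-space over $\F_q$ is defined by equations of degree at most $n$, then its geometric components of dimension at most $d$ contain $O_{n,r}(q^d)$ rational points. The dimension of a scheme is preserved by reduction at almost all primes. So if a system over a number field satisfies $R(c)$, then for almost all residue fields $\F_q$,
\begin{equation}\label{count}
\#\{\alpha\in\F_q^r\mid\rk\alpha\le\rho\}\ll_{n,r} q^{\rho/c}.
\end{equation}

For a system $Q$ over $\F_q$, in any characteristic, put
$$\Delta=\sum_{0\neq\alpha\in\F_q^r}q^{-(\rk\alpha)/3}.$$

\paragraph*{Lemma 1.1.} If $\Delta\le1/3$, then $Q$ has a nonsingular zero over $\F_q$.

\paragraph*{Proof.} Let $\psi$ be a nontrivial additive character of $\F_q$ and put
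$$\sigma(\alpha,\beta)=q^{-2n}\sum_{x,y\in\F_q^n}\psi\bigl(\alpha\cdot B(x,y)+\beta\cdot Q(x)\bigr).$$
Summing first over $y$ gives $|\sigma|\le q^{-\rk\alpha}$. For fixed $y$, the squared modulus of the sum over $x$ is at most $q^n\,\#\ker M_\beta$, so $|\sigma|\le q^{-(\rk\beta)/2}$. Hence
$$|\sigma(\alpha,\beta)|\le q^{-(\rk\alpha+\rk\beta)/3}.$$
The number of zeros of $Q$ in $\ker M_\alpha$ is $N_\alpha=q^{n-r}\sum_\beta\sigma(\alpha,\beta)$, and $\sigma(0,0)=1$. So the number of nonsingular zeros is at least
$$N_0-\sum_{\alpha\ne0}N_\alpha\ \ge\ q^{n-r}\bigl(1-\Delta-\Delta(1+\Delta)\bigr),$$
which is positive. \hfill$\Box$

\paragraph*{Lemma 1.2.} Suppose that whenever $\alpha_1,\dots,\alpha_s\in\F_q^r$ are linearly independent, $s\ge1$, and the forms $\alpha_i\cdot Q$ vanish on a subspace of $\F_q^n$ of codimension $t$, we have $t>4s$. Then $\Delta\ll_{n,r}q^{-1/3}$.

\paragraph*{Proof.} Let $\alpha\ne0$ have rank $\rho$. The tangent space at $\alpha$ of the scheme defined by the minors of size $\rho+1$ is
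$$\Theta=\{\beta\mid \beta\cdot B \text{ vanishes on }\ker M_\alpha\times\ker M_\alpha\}.$$
Its dimension $s$ is positive, since $\alpha\in\Theta$. For $\beta\in\Theta$, the restriction of $\beta\cdot Q$ to $\ker M_\alpha$ is zero if $q$ is odd, and is the square of a linear form if $q$ is even. So the forms given by a basis of $\Theta$ vanish on a subspace of codimension at most $\rho+s$. Thus $\rho+s>4s$, that is, $s\le(\rho-1)/3$.

It follows that the nonzero rational points of rank $\rho$ lie on components of dimension at most $(\rho-1)/3$. There are therefore $O_{n,r}(q^{(\rho-1)/3})$ of them. Now sum over $\rho$. \hfill$\Box$

\paragraph*{Proposition 1.3.} There is a number $q_0(n,r)$ with the following property. Let $F$ be a $p$-adic field whose residue field has more than $q_0(n,r)$ elements. Then every system $Q:F^n\to F^r$ satisfying $R(c)$ for some $c>16$ has a nonsingular zero over $F$.

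\paragraph*{Proof.} Let $O$ be the ring of integers and $\pi$ a parameter. We may assume that $Q$ has coefficients in $O$. Consider pairs of submodules $\Lambda\subset O^n$, $\Lambda'\subset O^r$, of finite colengths $\lambda,\lambda'$, such that $Q(\Lambda)\subset\Lambda'$. We claim that, uniformly over such pairs,
\begin{equation}\label{colength}
\lambda\ge \tfrac c4\,\lambda'-O(1).
\end{equation}

Suppose that, in some bases of $O^n$ and $O^r$, there are $s$ coordinates of $Q$ which vanish on the span of $n-t$ basis vectors. All their linear combinations have rank at most $2t$, so $t\ge cs/2$ by $R(c)$. Since $GL_n(O)\times GL_r(O)$ is compact, there is an integer $e$, depending only on $Q$, such that vanishing modulo $\pi^e$ already forces $t\ge cs/2$.

Choose bases in which $\Lambda=\bigoplus\pi^{u_i}O$ and $\Lambda'=\bigoplus\pi^{v_l}O$. Let $\tau\ge0$ be an integer. If $x$ is in the $O$-span of the basis vectors with $u_i\le\tau$, then $\pi^\tau x\in\Lambda$, so $Q_l(x)\in\pi^{v_l-2\tau}O$. Therefore
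$$\#\{i\mid u_i>\tau\}\ \ge\ \tfrac c2\,\#\{l\mid v_l\ge2\tau+e\}.$$
Summing over $\tau$ gives $\lambda\ge\frac c4(\lambda'-re)$, which proves \eqref{colength}.

Since $c>16$, the number $\lambda'$ is bounded on the set of pairs with $\lambda\le4\lambda'$. This set contains $(O^n,O^r)$. Choose a pair in it with $\lambda'$ maximal, and consider the reduced system
$$\Lambda/\pi\Lambda\longrightarrow\Lambda'/\pi\Lambda'.$$
It satisfies the hypothesis of (1.2). Otherwise it would map a subspace of codimension $t\le4s$ into a subspace of codimension $s\ge1$. The inverse images of these subspaces would form a pair with colengths $\lambda+t$ and $\lambda'+s$, contradicting maximality. By (1.2) and (1.1), the reduced system has a nonsingular zero once the residue field is large in terms of $n$ and $r$. Hensel's lemma lifts it. \hfill$\Box$

\section*{2. The systems attached to a form over a curve}

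Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$ of characteristic $0$. For a divisor $D$, write $L(D)=\{f\mid D+\dv f\ge0\}\cup\{0\}$. Since $L(D)\cap L(D')=L(\min(D,D'))$, Riemann--Roch gives
\begin{equation}\label{RR}
L(D)+L(D')=L(\max(D,D'))\quad\text{if }\deg\min(D,D')>2g-2.
\end{equation}

Fix a form $\varphi=a_1x_1^2+\dots+a_mx_m^2$ with $a_i\in k(C)^*$. Choose a divisor $A_0$ such that, at each point of $C$, at most $m/2$ of the divisors $A_0+\dv a_i$ have an odd coefficient. This is a choice of parity at each zero or pole of the $a_i$. For any divisor $A\equiv A_0 \pmod 2$, write
$$A+\dv a_i=2D_i+E_i,$$
where the coefficients of $E_i$ are $0$ or $1$. The $E_i$ do not depend on $A$, and each point lies on at most $m/2$ of them. Let $\Sigma$ be the union of their supports. The form $\varphi$ restricts to a system over $k$,
$$Q_A:\ L(D_1)\oplus\dots\oplus L(D_m)\longrightarrow L(A).$$
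For $0\ne f\in L(D_i)$ we have
\begin{equation}\label{mult}
a_ifL(D_i)=L(A-E_i-G),\quad\text{where } G=D_i+\dv f\ge0.
\end{equation}

\paragraph*{Proposition 2.1.} Let $0<c<m/2$. If $\deg A$ is large, then $Q_A$ satisfies $R(c)$.

\paragraph*{Proof.} We may assume that $k$ is algebraically closed. Put $d=\deg A$ and $\eta=\frac12-\frac cm>0$. The terms $O(1)$ below depend only on $g$ and the $E_i$. We have
$$\dim L(A)=d+O(1),\qquad \dim L(D_i)=d/2+O(1).$$
Only the values $\rho<c\dim L(A)$ need to be considered. Let $\alpha$ be a linear form on $L(A)$ with $\rk\alpha\le\rho$. Its rank is the sum of the ranks of the bilinear forms $\alpha(a_ixy)$ on the spaces $L(D_i)$.

We first show that $\alpha$ is supported on a divisor of controlled degree. For some $i$, the form $\alpha(a_ixy)$ has rank at most $\rho/m$. Fix an effective divisor $Y_0$ of degree $2g$, and let $U$ be the intersection of the radical of this form with $L(D_i-Y_0)$. Then $\dim U\ge\eta d-O(1)$. Let $Y\ge Y_0$ be the largest divisor with $U\subset L(D_i-Y)$. Then
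$$\deg(D_i-Y)\ge\eta d-O(1).$$
For two general elements $f,f'$ of $U$, the divisors $G=D_i+\dv f$ and $G'=D_i+\dv f'$ satisfy $\min(G,G')=Y$. Hence
$$\deg\bigl(A-E_i-\max(G,G')\bigr)=\deg Y\ge2g.$$
By \eqref{RR} and \eqref{mult}, $\alpha$ vanishes on $a_ifL(D_i)+a_if'L(D_i)=L(A-E_i-Y)$.

Choose a minimal effective divisor $Z\le E_i+Y$ such that $\alpha$ vanishes on $L(A-Z)$, and put $z=\deg Z$. For large $d$, the divisors $A-Z$ and $D_1-Z,\dots,D_m-Z$ have degree greater than $2g-2$. So local parameters identify $L(A)/L(A-Z)$ and each $L(D_l)/L(D_l-Z)$ with the $z$-dimensional algebra $\ms O_Z$. The $l$-th bilinear form becomes $\alpha(e_lxy)$, where $e_l$ is a local equation of $E_l$.

By the minimality of $Z$, $\alpha$ is nonzero on every minimal ideal of $\ms O_Z$. Thus $\alpha(xy)$ is nondegenerate on $\ms O_Z$, and the $l$-th form has rank $\dim e_l\ms O_Z$. This is $z$ minus the number of points common to $Z$ and $E_l$. If $Z$ contains exactly $j$ distinct points of $\Sigma$, we obtain
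$$\rho\ \ge\ \rk\alpha\ \ge\ mz-\tfrac m2j\ =\ \tfrac m2(2z-j).$$
The divisors $Z$ with given $z$ and $j$ form a family of dimension at most $z-j$. For each of them, the linear forms vanishing on $L(A-Z)$ form a space of dimension $z$. So the $\alpha$ of rank at most $\rho$ lie in finitely many constructible sets, each of dimension at most $2z-j\le2\rho/m\le\rho/c$. \hfill$\Box$

\section*{3. Systems of quadratic forms over number fields}

Until (3.3), $Q:\Z^n\to\Z^r$ is a system with integer coefficients which satisfies $R(c)$ over $\Q$ for some $c>4$. Put $\theta=2/c$, so that $2\theta<1$. Implied constants may depend on $Q$ and $c$. By \eqref{count}, there is a constant $\kappa_0$ such that for all large primes $p$,
\begin{equation}\label{ranksum}
\sum_{b\in\F_p^r}p^{-\theta(\rk b)/2}\le\kappa_0 .
\end{equation}

Fix such a prime and put $\omega=p^{r/\theta}$. For $j\ge0$ and $a\in(\Z/p^j)^r$, consider the lattice
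$$\Gamma_a=\{(x,y)\in\Z^{n}\times\Z^n\mid y\equiv M_ax \pmod{p^j}\}.$$
For a subspace $W\subset\Q^{2n}$ of dimension $l$, let $d_a(W)$ be the covolume of $\Gamma_a\cap W$ in its real span, with $d_a(0)=1$. Put
$$w_a(W)=\frac{\omega^{l^2}\,p^{j(l-n)/2}}{d_a(W)},\qquad H(a)=\max_W w_a(W).$$
The maximum exists because only finitely many $W$ have covolume below a given bound. We use the standard inequality ([EMM], Lemma 5.6)
\begin{equation}\label{submod}
d_a(W\cap W')\,d_a(W+W')\le d_a(W)\,d_a(W').
\end{equation}

\paragraph*{Lemma 3.1.} Let $\kappa=(2n+1)\kappa_0+1$, a constant independent of $p$. If $a'$ runs over the $p^r$ lifts of $a$ to $(\Z/p^{j+1})^r$, then
$$\sum_{a'}H(a')^\theta\le\kappa\,H(a)^\theta.$$

\paragraph*{Proof.} On the subspaces of the $\F_p$-vector space $\Gamma_a/p\Gamma_a$ we use the usual metric
$$\partial(V,V')=\dim V+\dim V'-2\dim(V\cap V').$$
We have $p\Gamma_a\subset\Gamma_{a'}\subset\Gamma_a$, and the image $V_{a'}$ of $\Gamma_{a'}$ has dimension $n$. If $a'=a''+p^jb$, then $\Gamma_{a'}\cap\Gamma_{a''}$ is cut out of $\Gamma_{a'}$ by the condition $M_bx\equiv0 \pmod p$. Hence
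$$\partial(V_{a'},V_{a''})=2\rk b.$$

Fix $W$ of dimension $l$. The image $\overline W$ of $\Gamma_a\cap W$ has dimension $l$, and the index of $\Gamma_{a'}\cap W$ in $\Gamma_a\cap W$ is $p^{\,l-\dim(\overline W\cap V_{a'})}$. Therefore
\begin{equation}\label{step}
w_{a'}(W)=p^{-\partial(\overline W,V_{a'})/2}\,w_a(W)\le w_a(W).
\end{equation}
Choose the lift $a''$ with $V_{a''}$ closest to $\overline W$. For $a'=a''+p^jb$, the triangle inequality gives $\partial(\overline W,V_{a'})\ge\rk b$. By \eqref{ranksum},
\begin{equation}\label{one}
\sum_{a'}w_{a'}(W)^\theta\le\kappa_0\,w_a(W)^\theta.
\end{equation}

Call $W$ {\it large} if $w_a(W)>H(a)/\omega$. If $W\ne W'$ both have dimension $l$, then $W\cap W'$ and $W+W'$ have dimensions $l-t$ and $l+t$ with $t\ge1$. By \eqref{submod},
$$w_a(W)\,w_a(W')\le\omega^{-2t^2}w_a(W\cap W')\,w_a(W+W')\le\omega^{-2}H(a)^2.$$
So there is at most one large subspace in each of the $2n+1$ dimensions. By \eqref{step},
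$$H(a')^\theta\le p^{-r}H(a)^\theta+\sum_{W\text{ large}}w_{a'}(W)^\theta.$$
Sum over $a'$ and apply \eqref{one}. \hfill$\Box$

\vskip 5mm

Write $e(\xi)=e^{2\pi i\xi}$. Let $|\cdot|$ be the maximum norm and $\|\cdot\|$ the distance to the nearest integer or integer vector. For an integer $T\ge2$ and $\alpha\in(\R/\Z)^r$, put
$$S(\alpha)=T^{-n}\sum_{x\in\Z^n,\ |x|\le T}e(\alpha\cdot Q(x)).$$

\paragraph*{Proposition 3.2.} For every $\varepsilon>0$,
$$\int_{(\R/\Z)^r}|S(\alpha)|^{2\theta}\,d\alpha\ll_\varepsilon T^{-2r+\varepsilon}.$$

\paragraph*{Proof.} Let $N(\alpha)$ be the number of $h\in\Z^n$ with $|h|\le T$ and $\|M_\alpha h\|\le1/T$. Expanding the square and summing geometric series gives
$$|S(\alpha)|^2\ll T^{-2n}\sum_{|h|\le2T}\ \prod_{i=1}^n\min\bigl(T,\|(M_\alpha h)_i\|^{-1}\bigr).$$
Cut the range of $h$ into $O(1)$ cubes of side $T$, and cut $(\R/\Z)^n$ into cubes of side $1/T$. Taking differences, we see that at most $N(\alpha)$ vectors $h$ in a cube of the first kind have $M_\alpha h$ in a given cube of the second kind. Summing over the cubes,
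$$|S(\alpha)|^2\ll(\log T)^n\,T^{-n}N(\alpha).$$

Let implied constants now depend on $p$, and choose $j$ with $T^2\le p^j<pT^2$. For $\alpha\in[0,1)^r$, let $a$ be the coordinatewise integer part of $p^j\alpha$. If $|h|\le T$ and $|M_\alpha h-z|\le1/T$ with $z\in\Z^n$, then
$$(h,\ M_ah-p^jz)$$
is a vector of $\Gamma_a$ of length $O(T)$. Let $W$ be the span of these vectors and $l$ its dimension. The lattice $\Gamma_a\cap W$ contains $l$ independent vectors of length $O(T)$, so it has a fundamental domain of diameter $O(T)$. Comparing volumes gives
$$N(\alpha)\ll T^l/d_a(W)\ll T^nH(a).$$
Applying (3.1) $j$ times, we find
$$\int|S(\alpha)|^{2\theta}d\alpha\ll(\log T)^n\,p^{-jr}\sum_{a \bmod p^j}H(a)^\theta\ll(\log T)^n\,T^{-2r}\kappa^j.$$
Finally $\kappa^j\le\kappa\,T^{2\log\kappa/\log p}$, and we may take $p$ as large as we like. \hfill$\Box$

\paragraph*{Theorem 3.3.} Let $Q$ be a system over a number field $k$ satisfying $R(c)$ for some $c>4$. If $Q$ has a nonsingular zero over every completion of $k$, then it has a nontrivial zero over $k$.

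\paragraph*{Proof.} View $Q$ as a map of $\Q$-vector spaces. Over $\overline\Q$ it becomes the direct product of the conjugates of $Q$. Ranks add in such a product, so $R(c)$ still holds. There are also nonsingular zeros over $\R$ and over every $\Q_p$. Thus we may assume that $k=\Q$ and that $Q$ has integer coefficients.

The number of integer zeros with $|x|\le T$ is $T^n\int S$. Condition $R(c)$ with $\rho=n$ gives $n>4r$. So it suffices to show that $T^{2r}\int S$ has a positive limit along some sequence $T\to\infty$.

Give $\Omega=(\Q/\Z)^r\times\R^r$ the product of counting measure and Lebesgue measure. Let $\Omega(X)$ be the set of $(\gamma,\beta)$ such that $\gamma$ has order at most $X$ and $|\beta|\le X$. Its measure is $O(X^{2r+1})$. Let $X$ be a large power of $2$ and $T=X^{2r+4}$. The map
$$(\gamma,\beta)\mapsto\gamma+\beta/T^2\in(\R/\Z)^r$$
is injective on $\Omega(2X)$. Let $\mathfrak m$ be the complement of the image of $\Omega(X)$.

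\textbf{Minor arcs.} Define $\delta>0$ by $T^{4r\delta}=X$; it depends only on $r$. Dirichlet's approximation theorem, with denominators up to $T^{2-3\delta}$, and Weyl's inequality ([D], Lemma 3.1) give the following alternative for a real number $\xi$. Either $\xi$ is within $T^{3\delta-2}$ of a fraction with denominator at most $T^{3\delta}$, or
$$\sum_{t\in J}e(\xi t^2+\xi't)\ll T^{1-\delta}$$
uniformly in $\xi'\in\R$ and in intervals $J$ of at most $2T+1$ integers.

By $R(c)$ with $\rho=0$, we can fix $x_1,\dots,x_r\in\Z^n$ with $Q(x_1),\dots,Q(x_r)$ linearly independent. Suppose the first alternative holds for every $\xi=\alpha\cdot Q(x_i)$. Solving for $\alpha$, we see that it is within $O(T^{3\delta-2})$ of a rational vector with denominator $O(T^{3r\delta})$. Hence $\alpha\notin\mathfrak m$.

So for $\alpha\in\mathfrak m$, the second alternative holds for some $i$. Splitting the range of $x$ into $O(T^{n-1})$ progressions with difference $x_i$ gives $S(\alpha)\ll T^{-\delta}$. Since $2\theta<1$, (3.2) yields, for some $0<\eta<1$,
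\begin{equation}\label{minor}
T^{2r}\int_{\mathfrak m}|S|\ll T^{-\delta(1-2\theta)+\varepsilon}\ll X^{-\eta}.
\end{equation}

\textbf{Major arcs.} For $\gamma$ of order $v$, put
$$G(\gamma)=v^{-n}\sum_{x\bmod v}e(\gamma\cdot Q(x)),\qquad I(\beta)=\int_{[-1,1]^n}e(\beta\cdot Q(x))\,dx.$$
Split the sum $S$ into classes modulo $v$ and compare each part with an integral. On $\Omega(2X)$ this gives
$$S(\gamma+\beta/T^2)=G(\gamma)I(\beta)+O(X^2/T).$$
The integral of the error over $\Omega(2X)$ is $O(1/X)$. The image of $\Omega(2X)\setminus\Omega(X)$ lies in $\mathfrak m$. So \eqref{minor} gives both
$$T^{2r}\int S=\int_{\Omega(X)}GI+O(X^{-\eta})\quad\text{and}\quad\int_{\Omega(2X)\setminus\Omega(X)}|GI|\ll X^{-\eta}.$$
Summing the second estimate over the powers $X$ of $2$ shows that $GI$ is integrable on $\Omega$. Since $G(0)\ne0$ and $I$ is continuous with $I(0)\neq0$, both $\sum G$ and $\int I$ converge absolutely. By the first estimate, $T^{2r}\int S$ tends to their product.

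\textbf{Positivity.} By the Chinese remainder theorem, $\sum G$ is the absolutely convergent product over all primes $p$ of the numbers
$$\lim_{j\to\infty}p^{j(r-n)}\,\#\{x\bmod p^j\mid Q(x)\equiv0 \bmod p^j\}.$$
Each is positive, because $Q$ is a submersion at some zero in $\Z_p^n$. So $\sum G>0$.

The function $I$ is the Fourier transform of the image $\mu$ under $Q$ of Lebesgue measure on $[-1,1]^n$. As $I$ is integrable, $\mu$ has a continuous density, whose value at $0$ is $\int I$. Since $Q$ is a submersion at some zero in $(-1,1)^n$, the ball of small radius $t$ about $0$ has $\mu$-measure $\gg t^r$. So $\int I>0$. \hfill$\Box$

\section*{4. Finiteness of the $u$-invariant}

\paragraph*{Theorem 4.1.} Let $K$ be the function field of a curve over a totally imaginary number field $k$. Then $u(K)\le32$.

\paragraph*{Proof.} Replacing $k$ by its algebraic closure in $K$, we may write $K=k(C)$ with $C$ as in Section 2. Let $\varphi$ be a nondegenerate diagonal form of dimension $33$ over $K$, and fix $c$ with $16<c<33/2$. By (2.1), there is a divisor $A$ such that $Q_A:k^n\to k^r$ satisfies $R(c)$. Let $q_0=q_0(n,r)$ be as in (1.3).

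Choose an odd integer $e$ with $2^e>q_0$, and a nonempty finite set of primes of $k$ containing all those of norm at most $q_0$. By the Chinese remainder theorem, some monic polynomial of degree $e$ over the integers of $k$ is irreducible modulo each of these primes. It defines an extension $k'/k$ of degree $e$ in which they are inert. So every residue field of $k'$ has more than $q_0$ elements.

By (1.3), $Q_A$ has a nonsingular zero at every finite place of $k'$. In particular the variety of nonsingular zeros is nonempty. It therefore has points at the infinite places, which are all complex. By (3.3), $Q_A$ has a nontrivial zero over $k'$. Thus $\varphi$ is isotropic over $k'(C)$, an extension of $K$ of degree $e$. By Springer's theorem ([La], VII.2.7), a form which becomes isotropic in an extension of odd degree is already isotropic. \hfill$\Box$

\section*{5. The exact value}

We now use Leep's theorem [Le]: over the function field of a curve over any $p$-adic field, every quadratic form of dimension at least $9$ is isotropic. To apply (3.3), we must turn these local zeros of $\varphi$ into nonsingular zeros of a single system $Q_A$.

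Keep the notation of Section 2, with $m=9$. In the next two lemmas the ground field is a $p$-adic field $F$. Call a divisor $A\equiv A_0\pmod2$ {\it good} if $\deg D_i>2g$ for all $i$ and $Q_A$ has a nonsingular zero over $F$. Recall that a form of rank at least $5$ over a $p$-adic field has a nonsingular zero.

\paragraph*{Lemma 5.1.} There is a good divisor.

\paragraph*{Proof.} Let $D_i^0$ be the divisors attached to $A_0$. Choose reduced effective divisors $Z_2,\dots,Z_9$ of large degree, disjoint from each other and from $\Sigma$. At each point $P$ of $\Sigma\cup Z_2\cup\dots\cup Z_9$, select five indices $i$ with $P\notin E_i$, avoiding $1$ and $l$ if $P\in Z_l$. The residue form in these five variables is isotropic over $F(P)$. By Hensel's lemma, $\varphi$ has a zero $x$ over the completion of $F(C)$ at $P$ such that the coefficient of $P$ in $D_i^0+\dv x_i$ is
\begin{itemize}
\item nonnegative for all $i$,
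\item zero for some selected $i$, and
\item positive (or $x_i=0$) for the unselected $i$.
\end{itemize}
These conditions are open. By Leep's theorem, the smooth variety $\{\varphi=0,\ x\ne0\}$ is rational over $F(C)$, so it satisfies weak approximation. Hence there is a zero $x$ over $F(C)$, with all $x_i\ne0$, which meets the conditions at every such $P$.

Put $A=A_0-2\min_i(D_i^0+\dv x_i)$, and for this $A$ put $G_i=D_i+\dv x_i$. Then
$$G_i\ge0,\qquad\min_i(E_i+G_i)=0,\qquad\min(G_1,G_l)\ge Z_l\quad(l\ge2).$$
In particular $\deg D_i=\deg G_i>2g$. By \eqref{mult}, the image of $B(x,\cdot)$ is $\sum_iL(H_i)$, where $H_i=A-E_i-G_i$. For $l\ge2$,
$$\deg\min(H_1,H_l)\ge\deg Z_l-\tfrac12(\deg E_1+\deg E_l)>2g-2.$$
Repeated use of \eqref{RR} shows that the image is $L(\max_iH_i)=L(A)$. \hfill$\Box$

\paragraph*{Lemma 5.2.} If $A$ is good and $\deg Z>2g$, then $A+2Z$ is good.

\paragraph*{Proof.} Up to isomorphism, $Q_{A+2Z}$ depends only on the class of the very ample divisor $Z$. So we may assume that $Z$ is effective, reduced and disjoint from $\Sigma$. Put $\ms E=\bigoplus\ms O(D_i)$ and $\ms L=\ms O(A)$. Let $x$ be a nonsingular zero of $Q_A$, and let $\ms N$ be the kernel of $B(x,\cdot):\ms E\to\ms L$.

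This map is onto on global sections, $\ms L$ is globally generated, and $H^1(\ms E)=0$. So it is a surjection of sheaves and $H^1(\ms N)=0$. Hence also $H^1(\ms N(Z))=0$, and the maps
$$H^0(\ms N(Z))\to\ms N(Z)|_Z,\qquad B(x,\cdot):H^0(\ms E(Z))\to H^0(\ms L(Z))$$
are onto.

At $P\in Z$, the fibre of $\ms N$ is the orthogonal of the nonzero isotropic vector $x(P)$, and $\varphi$ has rank $7$ on it. So we can choose $y_0\in H^0(\ms N(Z))$ whose value at each $P\in Z$ is a nonsingular zero of the form on the fibre of $\ms N(Z)$. Then the section $\varphi(y_0)$ of $\ms L(2Z)$ lies in $H^0(\ms L(Z))$. It therefore equals $-B(x,z_0)$ for some $z_0\in H^0(\ms E(Z))$.

For $t\in F$, define $\Phi_t:H^0(\ms N(Z))\times H^0(\ms E(Z))\to H^0(\ms L(2Z))$ by
$$\Phi_t(y,z)=\varphi(y)+B(x,z)+tB(y,z)+t^2\varphi(z).$$
Then $\Phi_0(y_0,z_0)=0$. The derivative of $\Phi_0$ at this point is onto, since its image contains $H^0(\ms L(Z))$ and maps onto $\ms L(2Z)|_Z$. By the implicit function theorem, for small $t\ne0$ the map $\Phi_t$ has a zero $(y,z)$ at which its derivative is onto. Since $\varphi(x+ty+t^2z)=t^2\Phi_t(y,z)$ identically, $x+ty+t^2z$ is a nonsingular zero of $Q_{A+2Z}$. \hfill$\Box$

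\paragraph*{Theorem 5.3.} Let $K$ be the function field of a curve over a totally imaginary number field $k$. Then $u(K)=8$.

\paragraph*{Proof.} Write $K=k(C)$ as before. Let $\varphi$ have dimension $9$, and fix $c$ with $4<c<9/2$. By (2.1), choose $A_1$ of large degree such that $Q_{A_1}$ satisfies $R(c)$. At almost every finite place, the reduction of $Q_{A_1}$ has no nonzero $\alpha$ of rank $0$, and \eqref{count} gives $\Delta\ll q^{1/c-1/3}$. By (1.1) and Hensel's lemma, $A_1$ is good over $k_v$ for almost all finite $v$.

At each of the remaining finite places, (5.1) provides a good divisor on $C_{k_v}$. By (5.2), every divisor $A\equiv A_0\pmod 2$ on $C$ of large enough degree is then good at all finite places. The system $Q_A$ also has nonsingular zeros at the complex places, and it satisfies $R(c)$ by (2.1). So $\varphi$ is isotropic by (3.3), and $u(K)\le8$.

For the reverse inequality, let $\pi$ be a parameter at a closed point of $C$. The residue field is a number field, so it has an anisotropic form of dimension $4$. If $\psi$ is a lift of this form, then $\psi\perp\pi\psi$ is anisotropic over $K$. \hfill$\Box$

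\section*{References}

\begin{enumerate}

\item[{[Bi]}] B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A {\bf 265} (1962), 245--263.

\item[{[BGHM]}] P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, arXiv:1004.5123.

\item[{[CTPS]}] J.-L. Colliot-Th\'el\`ene, R. Parimala and V. Suresh, \emph{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, arXiv:0812.3099.

\item[{[D]}] H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge University Press, 2005.

\item[{[EMM]}] A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. {\bf 147} (1998), 93--141.

\item[{[HB]}] D. R. Heath-Brown, \emph{Zeros of systems of $p$-adic quadratic forms}, Compos. Math. {\bf 146} (2010), 271--287.

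\item[{[KKLM]}] S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. {\bf 133} (2017), 253--277.

\item[{[KY]}] W. Kim and K. Yeon, \emph{On systems of quadratic forms in many variables}, arXiv:2611.40098.

\item[{[La]}] T. Y. Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. {\bf 67}, Amer. Math. Soc., 2005.

\item[{[Le]}] D. B. Leep, \emph{The $u$-invariant of $p$-adic function fields}, J. Reine Angew. Math. {\bf 679} (2013), 65--73.

\item[{[LPS]}] M. Lieblich, R. Parimala and V. Suresh, \emph{Colliot-Th\'el\`ene's conjecture and finiteness of $u$-invariants}, arXiv:1209.6418 (numbering of the September 2012 version).

\item[{[RM]}] S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. {\bf 213} (2018), 205--235.

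\item[{[Su]}] V. Suresh, \emph{Third Galois cohomology group of function fields of curves over number fields}, arXiv:1706.03089.

\end{enumerate}

\end{document}
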